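\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,a4wide,hyperref}
\swapnumbers
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{nota}[theo]{Notation}
\newtheorem{hypo}[theo]{Hypothesis}
\makeatletter\let\c@equation\c@theo\makeatother
\renewcommand{\theequation}{\thetheo}
\newcommand{\rem}{\smallskip\noindent\textit{Remark.}\ }
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\DD}{\mathbb D}
\newcommand{\OC}{\mathcal O}
\newcommand{\LC}{\mathcal L}
\newcommand{\MC}{\mathcal M}
\newcommand{\af}{\mathfrak a}
\newcommand{\std}{\mathrm{std}}
\newcommand{\Par}{\mathrm{Par}}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Hck}{Hck}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\CT}{CT}
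\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}

\begin{document}

\title[Cohomology of local shtuka spaces]{Regular parameters, translation functors and cohomology of local shtuka spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In \cite{Bo1} and \cite{Bo2}, Boyer computes each cohomology group of the Lubin--Tate tower. We extend this computation to local shtuka spaces, basic or not and for an arbitrary cocharacter, with coefficients in representations whose semisimple parameter is regular. For $GL_n$ this covers every irreducible representation with multiplicity free parameter. For split groups such as $GSp_{2n}$ and $GSpin_n$ it covers all constituents of regular principal series, as well as the supercuspidal representations obtained from them by Hecke operators. The Steinberg representation is covered in every Dynkin type. A closed formula gives the Jordan--H\"older constituents in each degree.
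\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The $\overline{\mathbb Q}_l$-cohomology of the Lubin--Tate tower is known in every degree by a theorem of Boyer \cite{Bo1}, of which \cite{Bo2} gives a shorter proof based on the mirabolic group. This tower is special in four ways: the group is $GL_n$, the cocharacter is $(1,0,\dots,0)$, the isocrystal is basic, and the coefficients are discrete series. For other local shtuka spaces, the results known to us are mainly of three kinds.
\begin{itemize}
\item The alternating sum of the cohomology is accessible by trace formulas, cf.\ \cite{Sh} and \cite{HKW}.
\item The individual groups are known for various parameters which admit no nonzero monodromy operator, cf.\ \cite{Han}, \cite{Ng} and \cite{Ham}. The cohomology is then concentrated in one degree.
\item Outside this range there are results on the supercuspidal part for $GSp_4$ \cite{IM}, and on period domains with constant coefficients \cite{DOR}. For $GL_n$, Hansen and Mann \cite{HM} deduce the categorical conjecture of \cite{FS} from a compatibility with Eisenstein series; this would turn the problem into one about coherent sheaves.
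\end{itemize}

The aim of this article is to relax the four restrictions together, unconditionally. We consider two arbitrary $G$-bundles $b,b'$ on the Fargues--Fontaine curve, an arbitrary representation $V$ of $\hat G$, and the cohomology $H^i(b,b',V)[\rho]$ of the corresponding space, with coefficients in an irreducible representation $\rho$ of $J_b$. We treat two cases, stated precisely in \ref{hyp}.
\begin{itemize}
\item[(A)] $G=GL_n$, and $\rho$ is any representation whose semisimple parameter $\phi$ is multiplicity free.
\item[(B)] $G$ is split, $\phi$ is the parameter of a regular character of a maximal torus, and $\rho$ belongs to a family which contains the constituents of the principal series. For exceptional groups $\phi$ is subject to a condition $(*)$, which holds for the Steinberg representation.
\end{itemize}
In both cases the pairs $(b,\rho)$ are indexed by the characters $\chi$ of the torus $S$ which centralizes $\phi$. Our main result, theorem \ref{main}, says that only the $\rho_{\chi'}$ occur in $H^i(b,b',V)[\rho_\chi]$. It also gives the class $W^i_{\chi'}$ of the Weil representation attached to $\rho_{\chi'}$ in degree $i$:
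$$\sum_i W^i_{\chi'}\,t^i=\sum_\lambda\,[V_\lambda]\prod_{\alpha\in\Sigma}F_\alpha(x_\alpha).$$
Here the $V_\lambda$ are weight spaces of $S$, the set $\Sigma$ consists of the coroots along which parabolic induction is reducible, the $x_\alpha$ are affine functions of $\lambda$, and $F_\alpha$ is an explicit sum of at most two powers of $t$.

The proof has three steps. The spectral action splits the Hecke operators into translation functors $E^\lambda$, which commute with Eisenstein series, cf.\ proposition \ref{commute}. Next, all constituents of the induced representation are shifted translates of one of them, cf.\ proposition \ref{principal}. Finally, semistability forces the stalks of suitable Eisenstein series to vanish, which gives a recursion in $\lambda$. From Boyer's theorem we use only the case of a segment of length two.

Translation functors were used by Nguyen \cite{Ng} in a situation where $\Sigma$ is empty. Lemma \ref{filt} is the standard argument with semi-infinite orbits, cf.\ \cite{BG}, \cite[\S IX.7]{FS} and \cite{Ham}. The shape of the answer is suggested by the coherent sheaves attached to regular parameters in \cite{He} and \cite{Ya}, and the cubes of \S\ref{sec-all} are the windows of \cite{SV}. The idea of fixing a degree by combining Artin vanishing with duality appears in \cite{Han}.

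We do not treat singular parameters, and we determine the action of the Weil group only up to semisimplification. In case (B) we do not compare the supercuspidal $\rho_\chi$ with other constructions, nor do we claim that the $\rho_\chi$ exhaust the representations with parameter $\phi$.

\section{Geometry of the stack of $G$-bundles}

Let $F/\mathbb Q_p$ be finite, with residue field $\mathbb F_q$ and Weil group $W_F$. Put $\Lambda=\overline{\mathbb Q}_l$ with $l\neq p$, and fix $\sqrt q\in\Lambda$. Uniformizers correspond to geometric Frobenius elements. Let $G$ be a split reductive group with split maximal torus $T$, and fix a rational Weyl invariant scalar product on $X_*(T)_\R$.

\begin{nota}
For a Levi subgroup $L\supset T$, put $\af_L=X_*(Z_L)_\R$. For $\omega\in\af_T$, let $Q_\omega$ be the parabolic subgroup whose roots are those which are $\geq0$ on $\omega$, and let $L_\omega$ be its Levi. If $Q$ has Levi $L$, we call $\omega\in\af_L$ \emph{$Q$-dominant} when $Q\subset Q_\omega$. We write $\bar Q$ for the opposite parabolic, $\xi_Q$ for the sum of the roots of the unipotent radical, $\delta_Q=|\xi_Q|$, and $\Ind_Q$, $r_Q$ for the normalized induction and Jacquet functors.
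\end{nota}

The components of $\Bun_G$ are indexed by the degree in $\pi_1(G)$, whose image in $\af_G$ is the slope. Signs are such that $\OC(1)$ has degree $1$. Each component has exactly one semistable, or basic, point, and this point is open. Any point $b$ comes from a semistable $L_\gamma$-bundle of some slope $\gamma$. We call $\gamma$ the Newton point of $b$, and write $J_b$ for the automorphism group of that $L_\gamma$-bundle. If a semistable $G$-bundle of slope $\gamma$ has a reduction to $Q$ of slope $\delta\in\af_L$, then
\begin{equation}\label{ss}
(\omega,\delta-\gamma)\leq0\quad\text{for every $Q$-dominant }\omega.
\end{equation}

We work in $D_{\mathrm{lis}}(\Bun_G,\Lambda)$, with the six functors of \cite[Notation]{HHS}; they come from \cite{Sch}, cf.\ also \cite[\S1]{TL}.

\begin{nota}
For a representation $\rho$ of $J_b$, put
$$\rho_!=i_{b!}(\rho\otimes\delta_{Q_\gamma}^{1/2})[-\langle\xi_{Q_\gamma},\gamma\rangle].$$
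The stalk $A_b$ of a sheaf $A$ is normalized so that $(\rho_!)_b=\rho$. We call $A$ \emph{finite} if it has finitely many nonzero stalks, each with total cohomology of finite length. We then put
$$[A:\rho]=\sum_i\,[H^i(A_b):\rho]\,t^i$$
for $\rho$ irreducible, and say that $\rho$ \emph{occurs} in $A$ if this is nonzero.
\end{nota}

By \cite[\S VII.7]{FS}, finite means compact and universally locally acyclic. The Hecke operators $T_V$ therefore preserve finite objects. They also commute with the Bernstein--Zelevinsky duality $\DD$, cf.\ \cite[IX.2.2]{FS}. We normalize them so that, for $\mathbb G_m$, the operator $T_{\std}$ raises the degree by one and its eigenvalue on a character is the corresponding character of $W_F$.

\begin{defi}
For $\rho$ a representation of $J_b$, we put $H^i(b,b',V)[\rho]=H^i\bigl((T_V\rho_!)_{b'}\bigr)$. This is a representation of $J_{b'}\times W_F$.
\end{defi}

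\rem Up to the above normalizations, which are trivial for basic points, $(T_V\rho_!)_{b'}$ is the compactly supported cohomology of the space of modifications of $b'$ which are isomorphic to $b$, with coefficients in $\rho$ tensored with the Satake sheaf $\mathcal S_V$. If $b'=1$, $b$ is basic and $V$ is minuscule, it is $R\Gamma_c(\MC_\infty,\Lambda)\otimes^L_{J_b}\rho\,[e](e/2)$, where $\MC_\infty$ is the local Shimura tower and $e$ its dimension, cf.\ \cite[\S IX.3]{FS}.

\smallskip
For $\Bun_L\xleftarrow{\mathfrak q}\Bun_Q\xrightarrow{\mathfrak p}\Bun_G$, put $\mathrm{IC}=\delta_Q^{1/2}[\dim\Bun_Q]$ and
$$\Eis_Q=\mathfrak p_!(\mathfrak q^*(-)\otimes\mathrm{IC}),\qquad \CT_Q=\mathfrak q_!(\mathfrak p^*(-)\otimes\mathrm{IC}).$$
We use the following facts from \cite[theorem 1.2.1 and \S2.2]{HHS}.
\begin{itemize}
\item $\Eis_Q$ preserves finite objects, $\Eis_{\bar Q}$ is left adjoint to $\CT_Q$, and $\DD\Eis_Q\simeq\Eis_{\bar Q}\DD$.
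\item Let $c$ be a semistable $L$-bundle with $Q$-dominant slope, let $b$ be its image in $\Bun_G$, and let $\tau$ be a representation of $J_c$. Then $Q$ defines a parabolic subgroup of $J_b$ with Levi $J_c$, and
\begin{equation}\label{eis}
\Eis_Q\tau_!\simeq(\Ind_Q\tau)_!,\qquad \RHom(\Eis_{\bar Q}\tau_!,A)\simeq\RHom_{J_c}(\tau,r_QA_b).
\end{equation}
\end{itemize}
Every irreducible representation $\rho$ of $J_b$ embeds in such an $\Ind_Q\tau$ with $\tau$ irreducible cuspidal. For $A$ finite we then have
\begin{equation}\label{detect}
\rho\text{ occurs in }A\ \Longrightarrow\ \RHom(\Eis_{\bar Q}\tau_!,A)\neq0.
\end{equation}
Indeed the summand of $r_QA_b$ with cuspidal support $\tau$ is nonzero, and $\tau$ embeds in its lowest cohomology group.

\begin{lemm}\label{filt}
Let $U$ be a representation of $\hat G^k$, and let $U=\bigoplus_\nu U^{(\nu)}$ be its grading by the cocharacter $\xi_Q$ of $Z(\hat L)$, acting diagonally. Then $T_U\Eis_Q$ has a finite $W_F^k$-equivariant filtration with graded pieces $\Eis_QT_{U^{(\nu)}}$. It is functorial in $U$ and compatible with restriction to the diagonal.
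\end{lemm}

\begin{proof}
By base change, $T_U\Eis_QA$ is a direct image with proper supports from the stack of $Q$-bundles equipped with a modification, with $k$ legs, of the induced $G$-bundle. This stack is stratified by semi-infinite orbits \cite[\S VI.3]{FS}. The stratum $\Hck^\nu_Q$ classifies the modifications of $Q$-bundles which increase $\langle\xi_Q,\deg\rangle$ by $\nu$. Excision gives the filtration.

To compute its pieces, factor the target map as
$$\Hck_Q^\nu\longrightarrow\Hck^\nu_L\times_{\Bun_L}\Bun_Q\longrightarrow\Bun_Q\times(\mathrm{Div}^1)^k\longrightarrow\Bun_G\times(\mathrm{Div}^1)^k .$$
The first arrow is the twist of $\mathrm{Gr}_Q\to\mathrm{Gr}_L$ by the target $Q$-bundle. Since the constant term corresponds under geometric Satake to restriction to $\hat L$, compatibly with fusion \cite[VI.9.6 and \S VI.11]{FS}, this arrow sends $\mathcal S_U$ to $\mathcal S_{U^{(\nu)}}[-\nu](-\nu/2)$. The shift is the change in $\dim\Bun_Q=-\langle\xi_Q,\deg\rangle$. The Tate twist cancels, because $T_{U^{(\nu)}}(A\otimes\delta_Q^{1/2})=T_{U^{(\nu)}}(A)\otimes\delta_Q^{1/2}(\nu/2)$; with several legs, both twists are read leg by leg. What remains is $\Eis_QT_{U^{(\nu)}}A$. Every step is functorial in $\mathcal S_U$ and commutes with base change in the legs.
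\end{proof}

Let $w\in W_F^k$, and let $h:\hat G^k\to\End V$ be equivariant for conjugation. Let $\hat G^k\times\hat G$ act on functions $f:\hat G^k\to V$ by $((g,g_0)f)(x)=g_0f(g_0^{-1}xg)$, and let $U$ be the subrepresentation generated by the functions $h(\cdot)v$. The maps $v\mapsto h(\cdot)v$ and $f\mapsto f(1)$ are equivariant for the diagonal $\hat G$. We obtain an endomorphism
$$z(h,w):T_V\longrightarrow T_U\xrightarrow{(w,1)}T_U\longrightarrow T_V .$$
Under the spectral action \cite[X.1.1]{FS}, it is given by $h(\varphi(w))$, where $\varphi$ is the universal parameter. For $V$ trivial these are the excursion operators.

\begin{defi}
A finite object \emph{has parameter} $\phi$ if every excursion operator acts on it by its value at the semisimple parameter $\phi$.
\end{defi}

\rem By lemma \ref{filt}, $\Eis_Q$ preserves this property. For $\rho$ irreducible, $\rho_!$ has a parameter. For tori, and for general linear groups and their inner forms, it is the semisimplification of the usual one, cf.\ \cite[\S\S IX.6--7]{FS} and \cite[theorem 1.0.3]{HKW}.

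\section{Induced representations with regular cuspidal support}

Let $M\supset T$ be a Levi subgroup and $\sigma$ an irreducible cuspidal representation of $M(F)$, with parameter $\phi$. Put $S=Z(\hat M)$ and $X=X^*(S)=\pi_1(M)$. Let $\Sigma\subset X$ be the set of weights $\alpha$ such that the representation $\hat{\mathfrak g}_\alpha$ of $W_F$ contains $|\cdot|^{-1}$.

\begin{hypo}\label{hyp}
From now on we are in one of the following cases.
\begin{itemize}
\item[(A)] $G=GL_n$ and $\sigma=\sigma_1\otimes\dots\otimes\sigma_s$, with the $\sigma_i$ pairwise nonisomorphic. Then $X=\Z^s$, and $\Sigma$ consists of the $e_i-e_j$ with $\sigma_j\simeq\sigma_i|\det|$. We also allow products of such data.
\item[(B)] The derived group of $G$ is simply connected, no root is twice a character, $M=T$, and $\sigma$ has trivial stabilizer in the Weyl group. Then $\Sigma$ consists of the coroots with $\sigma\circ\alpha=|\cdot|^{-1}$. We assume that
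\begin{equation*}
\text{every coroot in $\R\Sigma$ lies in $\tfrac12\Z\Sigma$.}\tag{$*$}
\end{equation*}
\end{itemize}
\end{hypo}

\rem Every split adjoint group is the adjoint group of a $G$ as in (B). Condition $(*)$ holds when $\Sigma$ is part of a base, for instance for the cuspidal support of the Steinberg representation. It is automatic in classical types, because the torsion of the quotient of $\Z^n$ by any set of vectors $\pm e_i\pm e_j$, $\pm e_i$, $\pm2e_i$ is killed by $2$.

\smallskip
In both cases $S$ is a torus, it is the centralizer of $\phi$ in $\hat G$, and $X$ is a lattice in $\af=\af_M$. For $Q$ with Levi $L\supset M$, let $\Sigma^L$ be the set $\Sigma$ for $L$, and let $\Sigma_Q$ be the set of $\alpha\in\Sigma\setminus\Sigma^L$ which are positive for $Q$. The letter $P$ denotes a parabolic with Levi $M$.

\begin{prop}[cf.\ {\cite[\S2]{Ze}} and \cite{Ro}]\label{rodier}
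The set $\Sigma$ is linearly independent. Up to isomorphism $\Ind_P\sigma$ depends only on $\Sigma_P$. It is multiplicity free, with constituents $\pi_I$ indexed by the subsets $I\subset\Sigma$, and $\sigma$ occurs in $r_P\pi_I$ if and only if $I=\Sigma_P$. Its socle is $\pi_{\Sigma_P}$ and its cosocle is $\pi_{\Sigma\setminus\Sigma_P}$.
\end{prop}

In particular hypothesis \ref{hyp} passes to every Levi $L\supset M$. Objects relative to $L$ carry a superscript $L$.

\begin{nota}
Let $(\omega_\alpha)$ be the basis of $\R\Sigma$ dual to $\Sigma$. For $J\subset\Sigma$, put $\alpha_J=\sum_{\alpha\in J}\alpha$, and let $L_J\supset M$ be the Levi with $\af_{L_J}=J^\perp$. Thus $\Sigma^{L_J}=J$. The symbol $\triangle$ denotes symmetric difference.
\end{nota}

\begin{lemm}\label{Pi}
Let $I,D\subset\Sigma$. For any $Q$ with $\Sigma^L=\Sigma\setminus D$ and $\Sigma_Q=I\cap D$, put $\Pi(I,D)=\Ind_Q\pi^L_{I\setminus D}$.
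\begin{enumerate}
\item $\Pi(I,D)$ is independent of $Q$. Its constituents are the $\pi_{I'}$ with $I'\triangle I\subset D$, its socle is $\pi_I$, and its cosocle is $\pi_{I\triangle D}$.
\item It has an increasing filtration whose $j$-th graded piece has as constituents those $\pi_{I'}$ with $|I'\triangle I|=j$.
\item It is induced from $Q_\omega$, from a representation with parameter $\phi$, in each of the following cases: $\omega\perp\Sigma$; $\omega=\omega_\beta$ with $\beta\in D\cap I$; $\omega=-\omega_\beta$ with $\beta\in D\setminus I$.
\end{enumerate}
\end{lemm}

\begin{proof}
One possible $Q$ is $Q_{\omega'}$, with $\omega'=\sum_{D\cap I}\omega_\alpha-\sum_{D\setminus I}\omega_\alpha$. By the geometric lemma and the regularity of $\sigma$, the representation $\sigma$ occurs in $r_P\Pi(I,D)$ exactly when it occurs in $r_{P\cap L}\pi^L_{I\setminus D}$. This gives the constituents. For suitable $P,P'\subset Q$, the representation $\Pi(I,D)$ embeds in $\Ind_P\sigma$, with $\Sigma_P=I$, and is a quotient of $\Ind_{P'}\sigma$. This gives its socle and cosocle. A subrepresentation of $\Ind_P\sigma$ is determined by its constituents, whence (1).

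For (2), take the sums of the $\Pi(I,D')$ with $D'\subset D$ and $|D'|\leq j$. For (3), take $Q=Q_{\omega+\eta\omega'}\subset Q_\omega$ with $\eta>0$ small.
\end{proof}

\section{Translation functors}

For $\lambda\in X$, let $V_\lambda$ be the weight space of $S$ in $V$, on which $W_F$ acts through $\phi$. For an endomorphism $z$ of $C$, let $C[z^{-1}]$ be the colimit of $C\xrightarrow zC\xrightarrow z\cdots$.

\begin{lemm}\label{transl}
There are exact functors $E^\lambda$, $\lambda\in X$, which preserve the objects with parameter $\phi$ and have the following properties on such objects $A$.
\begin{enumerate}
\item $E^0\simeq\mathrm{Id}$ and $E^\lambda E^{\lambda'}\simeq E^{\lambda+\lambda'}$. Moreover $E^\lambda$ adds to the degree the class of $\lambda$.
\item $T_VA\simeq\bigoplus_\lambda E^\lambda A\otimes V_\lambda$. The action of $W_F$ is triangular, and its diagonal part is the action on the $V_\lambda$.
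\item Let $z=z(h,w)$. If $h(\phi(w))$ is zero, then $(T_VA)[z^{-1}]=0$. If it is an $S$-equivariant projector onto a line of $V_\lambda$, then $(T_VA)[z^{-1}]\simeq E^\lambda A$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $\Par$ be the component through $\phi$ of the stack of Weil--Deligne parameters $(r,N)$. The $r$ are trivial on a fixed open subgroup $I'$ of inertia, normal in $W_F$, and they form a smooth affine variety $Y$. Let $\mathfrak m\subset R=\Lambda[Y]^{\hat G}$ be the ideal of $\phi$, and let $\hat R$ be the completion.

The orbit of $\phi$ is closed, with stabilizer $S$. Since $H^1(W_F/I',\hat{\mathfrak g})=\mathrm{Lie}\,S$, the unramified twists of $\phi$ by the $u\in S$ form a transversal slice. By Luna's slice theorem, $\hat R=\hat\OC_{S,1}$, and $\widehat\Par=\Par\otimes_R\hat R$ is the quotient by $S$ of a scheme of pairs $(u,N)$. By Nakayama's lemma, $N$ lies in $\bigoplus_{\alpha\in\Sigma}\hat{\mathfrak g}_{-\alpha}$.

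Let $\kappa:\widehat\Par\to\Par$ be the projection. Extend the spectral action by colimits to quasi-coherent complexes, and let $E^\lambda$ be the action of $\kappa_*\OC(\lambda)$. The cones of
$$\OC\to\kappa_*\OC\quad\text{and}\quad\kappa_*\OC(\lambda)\otimes\kappa_*\OC(\lambda')\to\kappa_*\OC(\lambda+\lambda')$$
vanish after tensoring with the Koszul complex on generators of $\mathfrak m$. As these generators act by zero on $A$, the object $A$ is a summand of its tensor product with that complex. Both maps therefore induce isomorphisms on $A$.

On $\widehat\Par$ the bundle attached to $V$ is $\bigoplus\OC(\lambda)\otimes V_\lambda$. This gives the decomposition in (2), hence also the finiteness and the degree of $E^\lambda A$. An endomorphism of this bundle is an $S$-equivariant function of $(u,N)$. As $\Sigma$ is linearly independent, it is triangular for the order defined by $\Sigma$, and its diagonal blocks do not involve $N$. Since $\mathfrak m$ kills $A$, these blocks act by their value at $(1,0)$. This proves the rest of (2), and (3).
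\end{proof}

\begin{prop}\label{commute}
Let $Q$ have Levi $L\supset M$, and let $A$ be a sheaf on $\Bun_L$ with parameter $\phi$. Then $E^\lambda\Eis_QA\simeq\Eis_QE^\lambda A$.
\end{prop}

\begin{proof}
Choose $V$ with $V_\lambda\neq0$, and an $S$-equivariant projector onto a line of $V_\lambda$. Choose $w\in W_F^k$ whose entries generate $W_F/\ker\phi$. The orbit of $\phi(w)$ in $\hat G^k$ is closed and isomorphic to $\hat G/S$. As $\hat G$ is reductive, the projector is the value at $\phi(w)$ of an equivariant map $h:\hat G^k\to\End V$.

The endomorphism $z(h,w)$ of $T_V\Eis_QA$ respects the filtration of lemma \ref{filt}, and acts on the graded pieces by $z(h|_{\hat L^k},w)$. Invert it, and apply \ref{transl}\,(3) to $G$ and to $L$. The whole object becomes $E^\lambda\Eis_QA$. One graded piece becomes $\Eis_QE^\lambda A$, and the others vanish.
\end{proof}

\begin{nota}
For $\psi\in X$, put $\LC(\psi)=E^\psi(\pi_\emptyset)_!$. This is a finite object whose endomorphisms are scalars and which has no negative self-extensions.
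\end{nota}

\begin{lemm}\label{support}
Let $b$ be semistable of slope $\gamma$, and suppose that $(E^\psi\Pi(I,D)_!)_b\neq0$. Then $\psi-\gamma=\sum_{\alpha\in\Sigma}x_\alpha\alpha$, with $x_\beta\leq0$ for $\beta\in D\cap I$ and $x_\beta\geq0$ for $\beta\in D\setminus I$.
\end{lemm}

\begin{proof}
Let $\omega$ be as in \ref{Pi}\,(3). By \eqref{eis} and \ref{commute}, the bundle $b$ has a reduction to $Q_\omega$ whose slope is the orthogonal projection of $\psi$ to $\af_{L_\omega}$. Hence $(\omega,\psi-\gamma)\leq0$ by \eqref{ss}.
\end{proof}

\begin{prop}\label{principal}
For every $I\subset\Sigma$, we have $(\pi_I)_!\simeq\LC(\alpha_I)[|I|]$.
\end{prop}

\begin{proof}
We argue by induction on $|\Sigma|$. Suppose first that $\Sigma=\{\alpha\}$. The $\pi_I$ are induced from $L_\Sigma$, so by \ref{commute} we may assume $G=L_\Sigma$. Then $G=GL_{2g}\times G'$, $M=GL_g\times GL_g\times G'$ and $\alpha=e_1-e_2$. In case (B) this uses that both the root and the coroot are primitive. The factor $G'$ is not modified in what follows, and we omit it.

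Let $\rho$ be the Jacquet--Langlands transfer of $\pi_\emptyset$ to the automorphism group of $\OC(1/2g)$. A subsheaf of colength one of this bundle is trivial, so $T_{\std^\vee}\rho_!$ is supported at $1$, where it is the cohomology of the Lubin--Tate tower. By \cite[th\'eor\`eme 2.3.5]{Bo1} and Poincar\'e duality, this cohomology consists of $g$ copies of the Steinberg representation $\pi_\emptyset$ in degree $0$, and $g$ copies of the Speh representation $\pi_\Sigma$ in degree $1$. By \ref{transl}\,(2), the nonzero objects $E^{-e_1}\rho_!$ and $E^{-e_2}\rho_!$ are therefore $(\pi_\emptyset)_!$ and $(\pi_\Sigma)_![-1]$, in some order.

Lemma \ref{support}, with $x_\alpha=1/2$, gives $\RHom(\rho_!,E^{e_1}\Pi(\Sigma,\Sigma)_!)=0$. As $\pi_\Sigma$ embeds in $\Pi(\Sigma,\Sigma)$, we must have $E^{-e_1}\rho_!\simeq(\pi_\emptyset)_!$. Hence $(\pi_\Sigma)_![-1]\simeq E^{-e_2}\rho_!\simeq\LC(\alpha)$.

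Now let $|\Sigma|\geq2$, $\beta\in\Sigma$ and $I\subset\Sigma\setminus\{\beta\}$. Put $\Phi=E^{\alpha_I}[|I|]$, and
$$A_I=\Pi(I,\{\beta\}),\qquad B_I=\Pi(I\cup\{\beta\},\{\beta\}).$$
By induction and \ref{commute}, $\Phi$ sends $(A_\emptyset)_!$ to $(A_I)_!$ and $(B_\emptyset)_!$ to $(B_I)_!$. By \ref{Pi}\,(1) there are nonzero maps $A_I\to B_I$, and each has kernel and cokernel $\pi_I$. Apply $\Phi$ to the cone of a nonzero map $A_\emptyset\to B_\emptyset$. With $Z=\Phi(\pi_\emptyset)_!$, we get a triangle
$$Z[1]\longrightarrow C_!\longrightarrow Z,$$
where the cohomology of $C$ is $\pi_I$ in degrees $-1$ and $0$.

For $b\neq1$ the bounded complex $Z_b$ is isomorphic to $Z_b[2]$, hence zero. Let $a$ and $a'$ be the lowest and highest degrees of $Z_1$. Then $H^a(Z_1)$ embeds in $H^{a-1}(C)$, and $H^{a'}(C)\simeq H^{a'}(Z_1)$. So $a=a'=0$ and $Z\simeq(\pi_I)_!$.

This proves the statement for every proper subset of $\Sigma$, including $\{\beta\}$. The same argument with the maps $B_I\to A_I$ gives $\Phi(\pi_{\{\beta\}})_!\simeq(\pi_{I\cup\{\beta\}})_!$, and hence the statement for $\Sigma$.
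\end{proof}

\section{Translates on the semistable locus}

Applying $E^\psi$ to $A_\emptyset$ and $B_\emptyset$ gives, for each $\beta\in\Sigma$, two triangles
\begin{equation}\label{triangles}
\begin{gathered}
\LC(\psi)\longrightarrow E^\psi\Pi(\emptyset,\{\beta\})_!\longrightarrow\LC(\psi+\beta)[1],\\
\LC(\psi+\beta)[1]\longrightarrow E^\psi\Pi(\{\beta\},\{\beta\})_!\longrightarrow\LC(\psi).
\end{gathered}
\end{equation}
Let $b$ be semistable of slope $\gamma$. By \ref{support}, $\LC(\psi)_b=0$ unless $\psi-\gamma=\sum x_\alpha\alpha$, and in that case
\begin{equation}\label{wall}
\LC(\psi+\beta)_b\simeq\begin{cases}\LC(\psi)_b&\text{if }x_\beta<0,\\ \LC(\psi)_b[-2]&\text{if }x_\beta>0.\end{cases}
\end{equation}
We are thus reduced to coordinates in $[0,1]$.

\begin{lemm}\label{window}
Let $\psi=\gamma+\sum\epsilon_\alpha\alpha\in X$, with $\gamma\in\af_G$ and $0\leq\epsilon_\alpha\leq1$. Put $J=\{\alpha:0<\epsilon_\alpha<1\}$. Then $\LC(\psi)$ is supported at the semistable point of its component. The cuspidal support of each representation occurring in it lives on an inner form of a Levi containing $L_J$.
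\end{lemm}

\begin{proof}
Let $\rho\subset\Ind_Q\tau$ occur in $\LC(\psi)$, as in \eqref{detect}, and let $\delta\in\af_L$ be the slope of the $L$-bundle carrying $\tau$. Since $\RHom(\Eis_{\bar Q}\tau_!,\LC(\psi))\neq0$, the parameter of $\tau$ is conjugate to $\phi$ in $\hat G$. The centralizer of this parameter contains $Z(\hat L)$ and is conjugate to $Z(\hat M)$. After conjugating $Q$ by the Weyl group, we may therefore assume that $L\supset M$ and that $\tau$ has parameter $\phi$.

For $y=\psi-\alpha_I$, proposition \ref{principal} gives $E^{-y}\LC(\psi)\simeq(\pi_I)_![-|I|]$. By \ref{commute} and adjunction,
$$\RHom\bigl(E^{-y}\tau_!,\CT_Q(\pi_I)_!\bigr)\neq0 .$$
So the trivial bundle has a reduction to $Q$ whose slope is the projection of $\delta-y$. By \eqref{ss}, $(\omega,\delta-y)\leq0$ for every $Q$-dominant $\omega$. By convexity this holds for every $y$ in the cube $\psi-\sum[0,1]\alpha$.

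Taking $y=\gamma$ and $\omega=\delta-\gamma$ gives $\delta=\gamma$, which is the first assertion. For $\beta\in J$, taking $y=\gamma\pm\eta\beta$ with $\eta$ small then gives $\beta\perp\af_L$, which is the second.
\end{proof}

\begin{coro}\label{integral}
If some $\pi_I$ occurs in $\LC(\psi)$, then $\psi\in\Z\Sigma$.
\end{coro}

\begin{proof}
By \eqref{wall} we may assume that $\psi$ is as in the lemma, with $\gamma=0$. The cuspidal support of $\pi_I$ lives on $M$, so $J=\emptyset$.
\end{proof}

\begin{prop}\label{cusp}
In the situation of lemma \ref{window}, suppose that $L_J=G$. Then $\LC(\psi)\simeq\tau_!$ for an irreducible cuspidal representation $\tau$.
\end{prop}

The difficulty is to show that there is no shift. For this we first prove a geometric lemma. As in \cite{Bo2}, the point is that the complement of the zero locus of one function is affine; the embedding in a polydisc follows \cite{We}.

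\begin{lemm}\label{artin}
Let $G=GL_n$, let $b,b'$ be semistable of degrees $d$ and $d+1$, and let $\tau$ be an irreducible cuspidal representation of $J_b$. Then $H^i(b,b',\std)[\tau]=0$ for $i<0$.
\end{lemm}

\begin{proof}
Work over an algebraically closed perfectoid field of characteristic $p$, and fix the leg $x$. The bundle $\mathcal E_b^\vee\otimes\mathcal E_{b'}$ is $\OC(1/n)^n$. By \cite[II.2.5]{FS}, its space of sections is a perfectoid open polydisc $\mathbb B$ of dimension $n$, and the determinant maps $\mathbb B$ to the open disc of sections of $\OC(1)$. Let $\MC\subset\mathbb B$ be the fibre over a section with divisor $x$. It is the zero locus of one function.

Let $\Omega\subset\mathbb P^{n-1}$ be the open locus of semistable subsheaves of $\mathcal E_{b'}$ of colength one at $x$. Then $\MC\to\Omega$ is a torsor under the kernel $J^1$ of the reduced norm of $J_b$, and our complex is $R\Gamma_c(\Omega,\tau)[n-1]$. The restriction of $\tau$ to $J^1$ is projective and finitely generated. It therefore suffices to show that $H^i_c(\MC/K,\Lambda)=0$ for $i<n-1$ and $K\subset J^1$ open and pro-$p$.

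Let $\mathbb B_r$ be the open polydisc of radius $r<1$. Both $\mathbb B_r$ and $\mathbb B_r\setminus\MC$ are increasing unions of rational subsets of closed polydiscs. Such a subset is the perfection of a smooth affinoid of dimension $n$. Its cohomology with coefficients in $\Z/l^a$ is finite \cite[6.1.1]{Hu}, and vanishes above degree $n$ \cite[theorem 7.3]{BM}. Passing to the limit and applying Poincar\'e duality, both spaces have $H^i_c=0$ for $i<n$. Hence
$$H^i_c(\MC\cap\mathbb B_r,\Z/l^a)=0\quad\text{for }i<n-1 .$$

Finally, $H^i_c(\MC/K,\Lambda)$ is the colimit, over the quasi-compact open subsets $W$, of the groups $\bigl(\varprojlim_aH^i_c(W,\Z/l^a)\bigr)\otimes\Lambda$. Given $W$, there are $r$ and $W'$ such that $\MC\cap\mathbb B_r$ lies between the preimages of $W$ and $W'$. As $K$ is pro-$p$, the transition map from $W$ to $W'$ vanishes for all $a$ when $i<n-1$.
\end{proof}

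\begin{proof}[Proof of proposition \ref{cusp}]
By \ref{window}, $\LC(\psi)$ is the extension by zero of a complex at a basic point $b$, with cuspidal cohomology. Being indecomposable, this complex has a single constituent $\tau$. There is a nonzero map through $\tau$ from its highest cohomology group to its lowest. As there are no negative self-extensions and only scalar endomorphisms, we get $\LC(\psi)\simeq\tau_![-m]$ for some $m\in\Z$. We must prove $m=0$.

\smallskip
(i) \emph{Duality.} Put $\sigma_y=E^y\sigma_!$ on $\Bun_M$, so that $\Eis_P\sigma_y\simeq E^y(\Ind_P\sigma)_!$. For $y\in\psi+\Z\Sigma$, the stalk at $b$ of this object has $\tau$ as its only constituent, by \ref{principal} and \eqref{wall}. If $\Sigma_P=I$, then $\RHom(\pi_I,\Ind_P\sigma)$ starts in degree $0$, and $E^{\psi-\alpha_I}(\pi_I)_!\simeq\tau_![|I|-m]$. Thus
\begin{equation}\label{lowest}
(\Eis_P\sigma_{\psi-\alpha_I})_b\ \text{ starts in degree }\ m-|I| .
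\end{equation}

For the contragredient $\sigma^\vee$, the set $\Sigma$ becomes $-\Sigma$, and $\psi^\vee=\psi-\alpha_\Sigma$ satisfies the hypothesis of the proposition. Let $m^\vee$ be its shift. We have
$$\DD\tau_!\simeq\tau_!^\vee[-\dim\af_G],\qquad\DD\sigma_\psi\simeq(\sigma^\vee)_\psi[-\dim\af_G-|\Sigma|].$$
For the second formula, note that $T_V\sigma_!$ is a multiple of the indecomposable object $\sigma_\psi$ when $V$ is a representation of $\hat M$ with central character $\psi$, and that $\DD$ commutes with $T_V$.

Take $P$ with $\Sigma_P=\Sigma$, so that $\pi_\emptyset$ is a quotient of $\Ind_P\sigma$. Then the complex
$$\RHom(\Eis_P\sigma_\psi,\tau_!)\simeq\RHom\bigl(\tau^\vee_!,\Eis_{\bar P}(\sigma^\vee)_\psi\bigr)[-|\Sigma|]$$
starts in degree $-m$. In particular it is nonzero, so $\tau^\vee$ is the unique constituent of $(\Eis_{\bar P}(\sigma^\vee)_\psi)_b$. By \eqref{lowest} for $(\sigma^\vee,\psi^\vee)$ and $I=-\Sigma$, the right side starts in degree $m^\vee$. Hence $m^\vee=-m$.

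\smallskip
(ii) \emph{Case} (B). Here $\sigma_y$ is the character $\sigma$ on the component $y$ of $\Bun_T$. By regularity, no difference of two elements of $\Sigma$ is a coroot. So $\Sigma$ is a base of the root system it generates. Let $w$ be the longest element of the Weyl group of that system. It exchanges $\Sigma$ and $-\Sigma$, and acts trivially on $X/\Z\Sigma$. The coordinates of $w\psi^\vee-\gamma$ lie in $(0,1)$, and are congruent to the $\epsilon_\alpha$. Hence $w\psi^\vee=\psi$.

Every coroot $\beta$ lies in $\R\Sigma$. By $(*)$, the element $\beta+w\beta=2\beta+(w\beta-\beta)$ lies in $\Z\Sigma$. Its coordinates have sum zero, so $\sigma$ is trivial on it. Therefore $w\sigma^\vee=\sigma\theta$, with $\theta$ trivial on all coroots. As $G_{\mathrm{der}}$ is simply connected, $\theta$ is a character of $(G/G_{\mathrm{der}})(F)$, and it defines a local system of rank one on $\Bun_G$. Conjugation by $w$ and the projection formula give
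$$\Eis_P(\sigma^\vee)_{\psi^\vee}\simeq(\Eis_{wP}\sigma_\psi)\otimes\theta .$$
By \eqref{lowest} with $I=\emptyset$, we get $m^\vee=m$. So $m=0$.

\smallskip
(iii) \emph{Case} (A). Our constructions are compatible with products. So we may assume $G=GL_n$ and $\Sigma=\{e_k-e_{k+1}:1\leq k<s\}$, and argue by induction on $s$. Let $b_d$ be the semistable point of degree $d$. Let $\psi_d\in\Z^s$ have partial sums $\lceil kd/s\rceil$, and let $m_d$ be the lowest degree of $\LC(\psi_d)_{b_d}$. Our $\psi$ is a $\psi_d$ with $d$ prime to $s$, and $\psi^\vee$ has the same degree.

Suppose that $d$ is prime to $s$. The partial sums of $\psi_d+e_s$ are at most those of $\psi_{d+1}$. By \eqref{wall}, $\LC(\psi_d+e_s)$ and $\LC(\psi_{d+1})$ have the same stalk at $b_{d+1}$. The first is a summand of $T_{\std}\LC(\psi_d)$, so lemma \ref{artin} gives $m_d\leq m_{d+1}$.

Suppose that $d$ is not prime to $s$. The Levi $L=L_J$ attached to $\psi_d$ is then proper, and by induction $\LC^L(\psi_d)\simeq\tau'_!$. For a suitable $Q$, the representation $\Ind_Q\pi^L_\emptyset$ surjects onto $\pi_\emptyset$. Applying $E^{\psi_d}$ gives a nonzero map $(\Ind_Q\tau')_!\to\LC(\psi_d)$. Hence $m_d\leq0$.

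If $s\geq2$, it follows that $m_d\leq0$ for every $d$. If $s=1$, then $m_0=0$ and $m_d$ is nondecreasing, so $dm_d\geq0$. The same conclusions hold for $\sigma^\vee$. In either case $m^\vee=-m$ forces $m=0$.
\end{proof}

\section{Cohomology sheaves of the translates}\label{sec-all}

\begin{defi}\label{labels}
For $\chi\in X$, let $\gamma=\gamma_\chi$ be the point of least norm in the cube $\chi-\sum_{\alpha\in\Sigma}[0,1]\alpha$. Write $\chi=\gamma+\sum\epsilon_\alpha\alpha$, and put
$$J=\{\alpha:0<\epsilon_\alpha<1\},\quad K=\{\alpha:\epsilon_\alpha=1\},\quad D=\{\alpha:(\gamma,\alpha)\neq0\},\quad\chi^\circ=\chi-\alpha_K .$$
\end{defi}

By convexity, $\gamma$ is characterized among the points of the cube by
\begin{equation}\label{kkt}
(\gamma,\alpha)>0\Rightarrow\epsilon_\alpha=1,\qquad(\gamma,\alpha)<0\Rightarrow\epsilon_\alpha=0 .
\end{equation}
In particular $\gamma\in\af_L$ for $L=L_J$. Proposition \ref{cusp} gives $\LC^L(\chi^\circ)\simeq\tau_!$, where $\tau$ is a cuspidal representation attached to a semistable $L$-bundle of slope $\gamma$. Let $b_\chi$ be the induced $G$-bundle. Its Newton point is $\gamma$, and its degree is the class of $\chi$.

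By \eqref{kkt} and the linear independence of $\Sigma$, there is a parabolic $Q\subset Q_\gamma$ with Levi $L$ and $\Sigma_Q=K$. For any such $Q$,
\begin{equation}\label{ind}
(\Ind_Q\tau)_!\simeq E^{\chi^\circ}\Pi(K,\Sigma\setminus J)_! ,
\end{equation}
so the left side is independent of $Q$. An element of the relative Weyl group of $J_{b_\chi}$ which fixes $\tau$ fixes the $\hat L$-conjugacy class of $\phi$. It is trivial, because the centralizer of $\phi$ lies in $\hat L$. Thus $\tau$ is regular, and $\Ind_Q\tau$ is multiplicity free with irreducible socle.

\begin{defi}
We let $\rho_\chi$ be the socle of $\Ind_Q\tau$. In particular $\rho_{\alpha_I}=\pi_I$.
\end{defi}

Every constituent of $\Ind_Q\tau$ embeds in some $\Ind_{Q'}\tau$ with $Q'\subset Q_\gamma$. By \eqref{kkt}, it is therefore $\rho_{\chi'}$, where $\chi'=\chi^\circ+\alpha_{\Sigma_{Q'}}$ has the same $\gamma$ and the same $J$ as $\chi$.

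\begin{lemm}\label{support2}
Suppose that $\rho_\chi$ occurs in $E^\psi\Pi(I,D')_!$. Then $\psi\in\chi+\Z\Sigma$. Writing $\psi-\gamma=\sum x_\alpha\alpha$, we have $x_\beta\leq0$ for $\beta\in D'\cap I$, and $x_\beta\geq0$ for $\beta\in D'\setminus I$.
\end{lemm}

\begin{proof}
By \ref{principal} for $L$,
$$\Eis_{\bar Q}\tau_!\simeq E^{\chi^\circ}(\Ind_{\bar Q}\pi^L_\emptyset)_!\simeq E^{\chi^\circ-\alpha_J}(\Ind_{\bar Q}\pi_J^L)_![-|J|].$$
By \eqref{detect}, a constituent of $\Ind_P\sigma$ therefore occurs in $E^y\Pi(I,D')_!$, both for $y=\psi-\chi^\circ$ and for $y=\psi-\chi^\circ+\alpha_J$. By \ref{principal} and \ref{integral}, these $y$ lie in $\Z\Sigma$. Their coordinates are respectively $\lfloor x_\alpha\rfloor$ and $\lceil x_\alpha\rceil$. Lemma \ref{support} at $b=1$ gives the inequalities.
\end{proof}

\begin{nota}\label{f}
For $\alpha\in\Sigma$ and $x\in\epsilon_\alpha+\Z$, put
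$$f^\chi_\alpha(x)=\begin{cases}t^{2\max(0,\lfloor x\rfloor)}&\text{if }\alpha\in J,\\ t^{2x-1}&\text{if }\alpha\in K\text{ and }x>0,\\ 1&\text{if }\alpha\notin J\cup K\text{ and }x\leq0,\\ 0&\text{otherwise.}\end{cases}$$
\end{nota}

\begin{prop}\label{stalks}
We have $[\LC(\psi):\rho_\chi]=0$ unless $\psi\in\chi+\Z\Sigma$. In that case, writing $\psi-\gamma=\sum x_\alpha\alpha$,
$$[\LC(\psi):\rho_\chi]=\prod_{\alpha\in\Sigma}f^\chi_\alpha(x_\alpha).$$
\end{prop}

\begin{proof}
The first assertion is contained in \ref{support2}. By that lemma and \eqref{triangles}, replacing $\psi$ by $\psi+\beta$ leaves the left side unchanged if $x_\beta<0$, and multiplies it by $t^2$ if $x_\beta>0$. The right side obeys the same rule. We may therefore assume $\psi=\chi^\circ+\alpha_I$ with $I\subset\Sigma\setminus J$. We must show that the left side is $t^{|K|}$ for $I=K$, and zero otherwise.

By \ref{principal} and Bernstein's second adjunction,
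$$\RHom\bigl(\Eis_{\bar Q}\tau_!,\LC(\psi)[|I|]\bigr)\simeq\RHom(\pi^L_\emptyset,r_Q\pi_I).$$
If this is nonzero, then $\sigma$ occurs in $r_P\pi_I$ for some $P\subset Q$, so $I=\Sigma_Q=K$ by \ref{rodier}. By \eqref{detect}, this settles the case $I\neq K$.

The object \eqref{ind} is a successive extension of the $\LC(\chi^\circ+\alpha_I)[|I|]$, each taken once. It contains $\rho_\chi$ exactly once, in degree $0$. Only the term $I=K$ can contribute, which gives the remaining case.
\end{proof}

\begin{coro}\label{structure}
\begin{enumerate}
\item The pairs $(b_\chi,\rho_\chi)$, $\chi\in X$, are pairwise distinct.
\item We have $(\rho_\chi)_!\simeq E^{\chi^\circ}\Pi(K,D)_!$. In particular $(\rho_\chi)_!\simeq\LC(\chi)[|K|]$ if $b_\chi$ is basic.
\item The cohomology groups of the stalks of $\LC(\psi)$ are direct sums of representations $\rho_\chi$.
\end{enumerate}
\end{coro}

\begin{proof}
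(1) Consider the $\psi$ such that $\rho_\chi$ occurs in $\LC(\psi)$ in the least possible degree. By \ref{stalks}, $\chi$ is the largest of them for the order defined by $\Sigma$.

We next make an observation. The representations with the same cuspidal support as $\rho_\chi$ are $\rho_{\chi'}$ with the same $\gamma$, $J$ and $\chi^\circ$. By \ref{stalks}, at most one of them occurs in a given $\LC(\psi)$, and it occurs once: its set $K$ is dictated by the signs of the $x_\alpha$.

(2) Suppose first that $\gamma\in\af_G$. By \ref{window}, $\LC(\chi)$ is supported at $b_\chi$. It is indecomposable, so its constituents all have the same cuspidal support. The observation and \ref{stalks} give $\LC(\chi)[|K|]\simeq(\rho_\chi)_!$, that is, $(\rho_\chi)_!\simeq E^{\chi^\circ}(\pi_K)_!$. In general, apply this to $L_\gamma$ and $\chi^\circ+\alpha_{K\setminus D}$, and then apply $\Eis_{Q_\gamma}$. We conclude by \eqref{eis} and \ref{commute}, since $\Sigma^{L_\gamma}=\Sigma\setminus D$ and $\Sigma_{Q_\gamma}=K\cap D$.

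(3) By (2), $(\rho_\chi)_!$ is a successive extension of shifts of $\LC(\chi)$, taken once, and of the $\LC(\chi^\circ+\alpha_I)$ with $\emptyset\neq I\triangle K\subset D$. The cube of such a $\chi^\circ+\alpha_I$ contains $\gamma_\chi$, but \eqref{kkt} fails there. Its point of least norm is therefore strictly shorter than $\gamma_\chi$. Only finitely many $\chi$ have $|\gamma_\chi|$ below a given bound. By induction on $|\gamma_\chi|$, all constituents of $\LC(\chi)$ belong to our family. Semisimplicity follows from the observation.
\end{proof}

\rem In case (A), every irreducible representation of any $J_b$ with parameter $\phi$ is a $\rho_\chi$. Indeed, let $(L,\tau')$ be its cuspidal support, with $L\supset M$ as in the proof of \ref{window}. By the Jacquet--Langlands correspondence \cite{DKV}, each factor of $\tau'$ corresponds to a segment of the $\sigma_i$, whose length is prime to the degree of the underlying bundle. Proposition \ref{cusp} provides a cuspidal $\tau$ for the same $L$-bundle with the same parameter. It corresponds to the same segments, so $\tau'\simeq\tau$.

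\rem In case (B), suppose that $J$ is a base of the coroots of $L=L_J$. Then $\pi_J^L$ is a character, which extends to a local system $\theta$ of rank one on $\Bun_L$. A shift of $(\pi_J^L)_!$ is a summand of some $T_V\tau_!$, so $\RHom(\tau_!,T_{V^\vee}\theta)\neq0$. The cohomology sheaves of $T_{V^\vee}\theta$ are multiples of $\theta$, so $\tau$ is the character given by $\theta$. In particular, if $\pi_\emptyset$ is the Steinberg representation, the $\rho_\chi$ with $b_\chi$ basic are the generalized Steinberg representations of the inner forms $J_{b_\chi}$.

\section{Cohomology of local shtuka spaces}

\begin{theo}\label{main}
Assume hypothesis \ref{hyp}. Let $\chi\in X$, with $\gamma,K,D,\chi^\circ$ as in \ref{labels}, and put $b=b_\chi$. Let $b'$ be any point of $\Bun_G$, and let $V$ be any representation of $\hat G$. Then $H^i(b,b',V)[\rho_\chi]$ has finite length, and in the Grothendieck group of $J_{b'}\times W_F$,
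$$\bigl[H^i(b,b',V)[\rho_\chi]\bigr]=\sum_{\chi':\ b_{\chi'}=b'}[\rho_{\chi'}]\otimes W^i_{\chi'},$$
where
$$\sum_iW^i_{\chi'}\,t^i=\sum_{\lambda\in\chi'-\chi+\Z\Sigma}[V_\lambda]\prod_{\alpha\in\Sigma}F_\alpha(x_\alpha).$$
Here $\chi^\circ+\lambda-\gamma_{\chi'}=\sum x_\alpha\alpha$ and, with $f=f^{\chi'}_\alpha$ as in \ref{f},
$$F_\alpha(x)=\begin{cases}f(x)&\text{if }\alpha\notin D\cup K,\\ t^{-1}f(x+1)&\text{if }\alpha\in K\setminus D,\\ f(x)+t^{-1}f(x+1)&\text{if }\alpha\in D\text{ and }x\cdot(\gamma,\alpha)\leq0,\\ 0&\text{if }\alpha\in D\text{ and }x\cdot(\gamma,\alpha)>0.\end{cases}$$
If $b$ is basic, these groups are semisimple representations of $J_{b'}$. For $G=GL_n$, the theorem applies to every $b$ and every irreducible representation of $J_b$ with multiplicity free parameter.
\end{theo}

\begin{proof}
By \ref{transl}\,(2) and \ref{structure}\,(2), we have to compute the stalks of
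$$C=E^\lambda(\rho_\chi)_!\simeq E^\psi\Pi(K,D)_!,\qquad\psi=\chi^\circ+\lambda .$$
By \ref{Pi}\,(2) and \ref{principal}, $C$ has an increasing filtration whose piece $\mathrm{gr}_j$ is a successive extension of the objects
$$C_I=\LC(\psi+\alpha_I)[|I|],\qquad I\triangle K\subset D,\quad|I\triangle K|=j .$$
By \ref{structure}\,(3), only the $\rho_{\chi'}$ occur in $C$, and the cohomology is semisimple when $D=\emptyset$.

Fix $\chi'$. By \ref{support2} and \eqref{kkt}, we have $[C:\rho_{\chi'}]=0$ unless $\psi\in\chi'+\Z\Sigma$ and $x_\alpha\cdot(\gamma,\alpha)\leq0$ for every $\alpha\in D$. Assume these conditions. By \ref{stalks},
$$[C_I:\rho_{\chi'}]=\prod_{\alpha\notin I}f_\alpha^{\chi'}(x_\alpha)\prod_{\alpha\in I}t^{-1}f^{\chi'}_\alpha(x_\alpha+1).$$
The sum of these polynomials over $I$ is $\prod F_\alpha(x_\alpha)$. It remains to show that nothing cancels in the spectral sequence of the filtration.

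Let $\alpha\in D$, and compare the two possible factors $f(x_\alpha)$ and $t^{-1}f(x_\alpha+1)$.
\begin{itemize}
\item If $x_\alpha=0$, exactly one of them is nonzero.
\item If $x_\alpha>0$, then $\alpha\notin K$, and the second is $t$ times the first.
\item If $x_\alpha<0$, then $\alpha\in K$, and the first is $t$ times the second.
\end{itemize}
So there is an integer $c$, independent of $I$, such that every nonzero $[C_I:\rho_{\chi'}]$ equals $t^{c+|I\triangle K|}$. Thus $\rho_{\chi'}$ occurs in $\mathrm{gr}_j$ only in degree $c+j$, and in $\mathrm{Fil}_{j-1}$ only in smaller degrees. The connecting maps from $\mathrm{gr}_j$ to $\mathrm{Fil}_{j-1}$ raise the degree, so their images do not contain $\rho_{\chi'}$. The multiplicities therefore add up.

The last assertion is the first remark after \ref{structure}.
\end{proof}

\rem Condition $(*)$ was used only in step (ii) of the proof of \ref{cusp}. Without it we have $\LC^L(\chi^\circ)\simeq\tau_![-m(\chi)]$ for some integer $m(\chi)$, and the formula holds after multiplying its right side by $t^{m(\chi')-m(\chi)}$. We expect these integers to vanish for all exceptional groups as well, but have not proved it.

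\begin{coro}\label{basic}
Suppose that $b=b_\chi$ and $b'$ are basic, and let $\gamma'$ be the slope of $b'$. A weight $\lambda$ contributes to $H^*(b,b',V)[\rho_\chi]$ exactly when $\chi+\lambda$ has the degree of $b'$ and
$$\chi+\lambda=\gamma'+\sum_{\alpha\in\Sigma}y_\alpha\alpha$$
for some real numbers $y_\alpha$. It then contributes the single term $\rho_{\chi'}\otimes V_\lambda$, in degree
$$-|K|+\sum_{\alpha\in\Sigma}\max\bigl(0,\lfloor y_\alpha\rfloor+\lceil y_\alpha\rceil-1\bigr).$$
Here $\chi'=\gamma'+\sum\epsilon'_\alpha\alpha$, where $\epsilon'_\alpha$ is the point of $[0,1]\cap(y_\alpha+\Z)$ closest to $y_\alpha$.
\end{coro}

\begin{proof}
We have $E^\lambda(\rho_\chi)_!\simeq\LC(\chi+\lambda)[|K|]$. The indicated $\chi'$ is the only one with $b_{\chi'}=b'$ for which the multiplicity in \ref{stalks} is nonzero.
\end{proof}

\rem Take $G=GL_n$, $\phi=\phi_1\oplus\dots\oplus\phi_s$ with $\phi_{k+1}=\phi_k|\cdot|$, $\chi=e_1$, $V=\std^\vee$ and $b'=1$. For $0\leq i<s$, the weight $-e_{i+1}$ contributes $\pi_I\otimes\phi_{i+1}^\vee$ in degree $i$, where $I=\{e_k-e_{k+1}:k\leq i\}$. This is the Poincar\'e dual of the main result of \cite{Bo1} and \cite{Bo2}.

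\rem For $\alpha\in D$ and $x\neq0$, the factor $F_\alpha(x)$ vanishes at $t=-1$. Non-basic spaces thus carry cohomology which alternating sums do not detect. For example, take $GL_5$, the cuspidal support of the Steinberg representation, $\gamma=(\frac12,\frac12,\frac13,\frac13,\frac13)$ and $\chi^\circ=(1,0,1,0,0)$. With $V=\bigwedge^2\std^\vee$ and $b'=1$, this is the Rapoport--Zink tower with slopes $\frac12$ and $\frac13$. The weight $-e_1-e_2$ has $x=(0,-1,0,0)$, and contributes the Steinberg representation in both degrees $-1$ and $0$.

\rem Take $G=GSp_4$ and $\phi=(1\oplus\theta)\otimes(|\cdot|^{-1/2}\oplus|\cdot|^{1/2})$, with $\theta$ a character of order two. Then $\Sigma=\{\alpha,\beta\}$ consists of two orthogonal coroots. The weights of the four-dimensional representation $V$ project to $\pm\alpha/2$ and $\pm\beta/2$. By \ref{cusp}, $\rho_{(\alpha+\beta)/2}$ is a supercuspidal representation of $GSp_4(F)$. Consider the basic Siegel tower, with coefficients in the $\rho_\chi$ such that $(\epsilon_\alpha,\epsilon_\beta)=(\frac12,1)$. By corollary \ref{basic}, this supercuspidal representation occurs once in each of the degrees $-1$ and $1$, and in no other degree. Such occurrences outside the middle degree are the subject of \cite{IM}.

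\end{document}
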